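\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,url}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\SL{\mathit{SL}(2,\mathbb{R})}
\def\sP{\mathcal{P}}
\def\sQ{\mathcal{Q}}
\def\sT{\mathcal{T}}
\def\sK{\mathcal{K}}
\def\sG{\mathcal{G}}
\def\dev{\mathit{dev}}
\def\sm{\smallsetminus}
\def\til{\widetilde}
\def\bi{\mathbf{i}}

\title[The unfolding of a generic polygon]{The unfolding of a generic polygon accumulates on every translation surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the infinite translation surface obtained by unfolding an irrational billiard table. For every $n\geq 3$, we show that the $\SL$-orbit of the unfolding of a Baire generic $n$-gon accumulates on every non-compact translation surface. In fact, any prescribed compact piece appears, with small error, for an open and dense set of $n$-gons. We also show that an open and dense set of $n$-gons, and in particular of triangles, has infinitely many families of periodic billiard paths.
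\end{abstract}

\maketitle

In this paper, we determine which translation surfaces can be seen inside the billiard of a generic polygon. Reflecting a polygon $P$ repeatedly in its sides produces a translation surface $S_P$, the \emph{unfolding} of $P$, whose straight lines are the billiard paths. If some angle of $P$ is an irrational multiple of $\pi$, then $S_P$ has infinite area.

Hooper \cite{Hoo14} studied a surface $S_1$ glued from two polygons inscribed in parabolas. He remarked that $S_1$ is a limit of surfaces coming from irrational billiards, and left this connection for later work. We show that every translation surface is such a limit, and that one triangle suffices to produce all of these limits.

Our main results hold for every $n\geq 3$:
\begin{itemize}
\item Every compact piece of a non-compact translation surface embeds, with small distortion, in an affine image of $S_P$ for an open and dense set of $n$-gons $P$. (See Theorem \ref{thm:universal}.)
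\item For a residual set of $n$-gons, every non-compact translation surface is a limit of surfaces in the $\SL$-orbit of $S_P$. (See Corollary \ref{cor:dense}.)
\item An open and dense set of $n$-gons has infinitely many families of periodic billiard paths. (See Theorem \ref{thm:periodic}.)
\end{itemize}

Section \ref{sect:context} discusses earlier work. Section \ref{sect:limit} describes the limiting process, and section \ref{sect:background} collects background. The results are stated precisely in section \ref{sect:results}, and the later sections contain the proofs.

\section{Context and future work}
\label{sect:context}

If $P$ is rational, then $S_P$ completes to a closed surface, and much of the dynamics is governed by the closure of its $\SL$-orbit \cite{EMM15}. Mirzakhani and Wright \cite{MW18} found infinitely many rational triangles for which this orbit is dense in a component of a stratum. For irrational $P$ there is no finite dimensional moduli space containing $S_P$. The topology of these surfaces was studied by Valdez \cite{Val09}; see also the book \cite{DHV24}. Hooper \cite{Hoo13} proposed studying them inside the space of all translation surfaces. Corollary \ref{cor:dense} is an analogue of the Mirzakhani--Wright theorem in this setting. Our notion of limit is modeled on Hooper's, and is defined directly in section \ref{sect:results}.

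Periodic billiard paths are plentiful in rational polygons \cite{Mas86}. For irrational polygons, they have been constructed in special regions of parameter space. These include the triangles with all angles at most $100$ degrees \cite{Sch09}, nearly isosceles triangles \cite{HS09}, and right triangles \cite{Tro05}. The closest precedent for Theorem \ref{thm:periodic} is \cite{Hoo07}, where Hooper finds open sets of polygons in which the number of periodic paths grows superlinearly. A recent preprint of Forni \cite{For26} announces that every polygon has at least one periodic path. We do not use that preprint, and its theorem does not imply ours.

Several ideas below come from earlier work. A periodic path survives all small perturbations when it is null-homologous in the doubled polygon with its vertices removed; see \cite{VGS92} and \cite{Hoo07}. Section \ref{sect:dyadic} adapts the method of \cite{MW18} to denominators which are powers of two. A conjugated rotation degenerates to a parabolic map in our limit, as it does in the construction of $S_1$. The commutator used in section \ref{sect:fold} is modeled on the doubled Fagnano path.

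Our methods give no lower bound for the measure of the open sets we construct, and say nothing about a polygon given in advance. Corollary \ref{cor:dense} fails for rational polygons, whose unfoldings have finite genus. We do not know if it holds for Lebesgue almost every triangle.

\section{The limiting process}
\label{sect:limit}

Let $\sP_n$ be the space of simple $n$-gons in the plane, topologized by the positions of the vertices. Write $\pi\theta_1,\ldots,\pi\theta_n$ for the angles of $P\in\sP_n$. The double $M_P$ of $P$ is a flat sphere with cone angles $2\pi\theta_i$. The unfolding $S_P$ is the smallest cover of $M_P$, with the vertices removed, whose linear holonomy is trivial.

A \emph{half-translation surface} $Y$ is a closed oriented surface with charts, away from a finite set $\Sigma$ of cone points, whose transition maps have the form $z\mapsto\pm z+c$. A cone point of angle $(k+2)\pi$ has \emph{order} $k\geq-1$, and a point of order $-1$ is a \emph{pole}. We write $\widehat Y$ for the holonomy double cover and $J$ for its involution.

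We start from special rational polygons. Call $P$ \emph{dyadic} if $\theta_i=a_i/d$, where $d\geq 8$ is a power of two and the $a_i$ are distinct integers. We require every $a_i$ to be odd, except that $a_n\equiv2\pmod 4$ when $n$ is odd. Then $S_P$ completes to a cyclic cover $X$ of $M_P$ of degree $d$. We have $X=\widehat Q$, where $Q\to M_P$ is the intermediate cover of degree $d/2$. An odd $a_i$ gives one cone point of $Q$ of order $a_i-2$, and an even $a_n$ gives two of order $a_n/2-2$. So $Q$ has $m$ cone points, all of odd order, where $m\geq4$ is the even number in $\{n,n+1\}$.

For $P'$ near $P$, let $Q(P')$ be the same topological cover with the metric pulled back from $M_{P'}$. Its linear holonomy consists of rotations. We will view $Q(P')$ in highly distorted affine coordinates, where small rotations look like shears. Two constructions describe the resulting limits.

\begin{definition}[Handles]
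Let $\sigma$ be a saddle connection of a half-translation surface $W$, and let $T$ be a flat torus containing an embedded segment with the same length and direction as $\sigma$. Cut along both segments and reglue crosswise. We say the resulting surface $Y$ is obtained by \emph{attaching} $T$ along $\sigma$. This adds $2$ to the order at each end of $\sigma$. The slit torus is a \emph{handle} of $Y$, and a maximal cylinder inside it is a \emph{handle cylinder}.
\end{definition}

The two boundary saddle connections of a handle bound a subsurface with trivial linear holonomy. So handles and their cylinders persist under small deformations of $Y$ in its stratum.

\begin{definition}[Refraction]
Let $\beta$ be a maximal cylinder in $Y$, oriented by a unit vector $u$, and set $N_\beta w=(u\wedge w)u$. For $\tau\in\R$, the \emph{refracted surface} $Y^\tau$ is obtained by changing the affine structure along the central closed geodesic of $\beta$. Each time a path crosses this geodesic from right to left, we compose its development with the shear which fixes the geodesic and has linear part $I+\tau N_\beta$.
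\end{definition}

If $\dev$ is a developing map of $Y$, then $\dev+\tau V_\beta$ is one for $Y^\tau$. Here $V_\beta$ is a continuous piecewise affine function with values in $\R u$, whose derivative jumps by $N_\beta$ across each lift of the central geodesic. In $Y^\tau$ the cylinder $\beta$ is still a flat cylinder with the same height and circumference. So a triangulation of $Y$ by saddle connections which contains $\partial\beta$ straightens to a triangulation of $Y^\tau$, and the triangles keep their areas.

\section{Background on translation surfaces}
\label{sect:background}

Let $g_t=\operatorname{diag}(e^{-t},e^t)$. We write $\sQ$ for a stratum of half-translation surfaces of some fixed area, and $\nu$ for its Masur--Veech probability measure. Results about translation surfaces apply to $\sQ$ through the double covers $\widehat Y$. We use the following.

\begin{enumerate}
\item[(B1)] A closed $\SL$-invariant subset of a stratum is a finite union of affine invariant submanifolds. There are countably many of these. Up to scaling, they are locally given in period coordinates by complex subspaces defined over $\R$ \cite{EMM15}.
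\item[(B2)] Project the tangent bundle of an affine invariant submanifold to absolute cohomology. The distinct Galois conjugates of this bundle are flat subbundles whose sum is direct \cite[Theorem 1.5]{Wri14}. Each is the direct sum of its $(1,0)$ and $(0,1)$ parts \cite{Fil16}.
\item[(B3)] If $\sQ$ is connected, then $\nu$ is ergodic for $g_t$ \cite{Mas82,Vee86}. If $Y$ has dense orbit, then the forward $g_t$-orbit of almost every rotation of $Y$ equidistributes for $\nu$ \cite{CE15}.
\item[(B4)] For every ergodic $g_t$-invariant probability measure on a stratum of translation surfaces, the second exponent of the Kontsevich--Zorich cocycle is less than one \cite{For02}.
\item[(B5)] The straight-line flow on a closed translation surface is ergodic in almost every direction \cite{KMS86}.
\item[(B6)] The number of maximal cylinders with circumference below a given bound is $\nu$-integrable \cite{EM01}.
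\item[(B7)] In genus at least five, a stratum with all orders odd is connected, unless the orders have the form $(k,k,l,l)$ \cite{Lan08}.
\end{enumerate}

By an \emph{affine surface} we mean a closed surface $Y$ with an affine structure away from a finite set $\Sigma$, which can be triangulated by straight segments with vertices in $\Sigma$. We assume that the holonomy preserves area and orientation, and that the linear holonomy is abelian. The surfaces $M_P$, $Q(P')$ and $Y^\tau$ are examples. Let $\til Y$ be the universal cover of $Y\sm\Sigma$, with the set $\til\Sigma$ of lifted vertices added. We say $Y_j\to Y$ if there are straight triangulations of the $Y_j$, identified with one of $Y$, and area preserving developing maps which converge at each point of $\til\Sigma$.

We will place the following pieces inside affine surfaces.

\begin{definition}[Ribbons]
Take a closed translation surface with a nonempty finite set of marked points, including all cone points, and with no horizontal saddle connection. Cut it along a short segment in every vertical direction at every marked point. The tips of these slits are the \emph{cusps}. Choose the lengths so that the horizontal leaf through a cusp contains no other cusp and no marked point. The resulting surface with boundary $K$ is a \emph{ribbon}.
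\end{definition}

The boundary of $K$ is straight except at the cusps. So we can triangulate $K$ with vertices at the cusps. An \emph{$\epsilon$-deformation} of $K$ is a translation surface $K'$ glued from triangles in the same pattern, such that the piecewise affine map $K\to K'$ has derivative within $\epsilon$ of the identity. We use this map to identify subsets of $K$ and $K'$.

A \emph{copy} of $K'$ in an affine surface $Y$ is a continuous map $\iota:K'\to Y$ which satisfies the following statements.
\begin{itemize}
\item It sends cusps into $\Sigma$.
\item Away from the cusps, it is an area and orientation preserving affine immersion into $Y\sm\Sigma$.
\item This immersion induces the zero map to $H_1(Y\sm\Sigma;\Z)$.
\end{itemize}
Let $C$ be a compact subset of the interior of $K$. The copy is \emph{separated on $C$} if the map $x\mapsto(\iota(x),D_x\iota)$ to the frame bundle is injective on $C$.

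\begin{lemma}[Stability]
\label{lem:stable}
Suppose $Y_j\to Y$, and $Y$ contains a copy of $K'$ which is separated on $C$. Then for each $\epsilon>0$ and all large $j$, the surface $Y_j$ contains a copy of an $\epsilon$-deformation of $K'$ which is separated on $C$.
\end{lemma}

\begin{proof}
Each triangle of $K'$ meets $\Sigma$ only at its corners, and crosses finitely many triangles of $\til Y$. So it persists in $Y_j$ with nearly the same shape. The new triangles form an immersed affine surface, and the immersion is homotopic to the old one. Since the linear holonomy of $Y_j$ factors through homology, it is trivial on this surface. So we have a translation surface. Finally, a locally injective map which is injective on a compact set stays injective there under this small perturbation.
\end{proof}

\section{Results}
\label{sect:results}

In the next two statements, singular points are removed from all translation surfaces. The only compact translation surfaces are then tori, and these can be included by removing a point.

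An \emph{$\epsilon$-embedding} of a compact set $C\subset Z$ in a translation surface $S$ is a piecewise affine embedding of a neighborhood of $C$ whose derivative is within $\epsilon$ of the identity. We say $Z$ is a \emph{limit} of a sequence $S_k$ if, for all $C$ and $\epsilon$, there is an $\epsilon$-embedding of $C$ in $S_k$ for all large $k$.

\begin{theorem}[Universality]
\label{thm:universal}
Let $n\geq3$, let $C$ be a compact subset of a non-compact translation surface, and let $\epsilon>0$. There is an open and dense set of $P\in\sP_n$ such that $C$ has an $\epsilon$-embedding in $A(S_P)$ for some $A\in\SL$.
\end{theorem}

\begin{corollary}[Dense orbits]
\label{cor:dense}
There is a residual set of $P\in\sP_n$ with the following property. Every non-compact translation surface is a limit of a sequence $A_k(S_P)$ with $A_k\in\SL$.
\end{corollary}

So the orbit of one unfolded triangle accumulates on Hooper's surfaces $S_c$, on every closed translation surface of genus at least two, and on the unfolding of every other polygon.

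The error $\epsilon$ does not affect a torus with a slit, since any small deformation of it is again a torus with a slit. This leads to the following.

\begin{theorem}[Infinitely many periodic paths]
\label{thm:periodic}
For every $n\geq3$, there is an open and dense subset of $\sP_n$ in which every polygon has infinitely many maximal families of parallel periodic billiard paths.
\end{theorem}

The proofs have two independent halves. Call a dyadic polygon \emph{good} if the stratum $\sQ$ of $Q$ is connected and the $\SL$-orbit of $Q$ is dense in it. We show in Proposition \ref{prop:good} that good polygons are dense, with $d$ as large as we like.

\begin{theorem}[Refracted surfaces are limits]
\label{thm:limit}
Let $P$ be a good polygon for which all the orders of $Q$ are sufficiently large in terms of $n$. Let $\beta$ be a handle cylinder in a surface $Y\in\sQ$, and let $\tau\in\R$. Then there are polygons $P_j\to P$ such that $Q(P_j)\to Y^\tau$.

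Moreover, consider paths in $Q(P_j)$ which cross a bounded number of triangles of the converging triangulations. Parallel transport along these paths agrees with parallel transport in $Q$ up to an error tending to zero.
\end{theorem}

\begin{theorem}[Ribbons in refracted surfaces]
\label{thm:fold}
Fix a ribbon $K$, a compact subset $C$ of its interior, $\epsilon>0$, and an even integer $m\geq4$. Let $\sQ$ be a stratum with $m$ cone points of odd order, whose orders and area are sufficiently large. Then there are $Y\in\sQ$, a handle cylinder $\beta\subset Y$ and $\tau\in\R$ such that $Y^\tau$ contains a copy of an $\epsilon$-deformation of $K$ which is separated on $C$.
\end{theorem}

\section{Dyadic polygons with dense orbit}
\label{sect:dyadic}

\begin{proposition}
\label{prop:good}
Every nonempty open subset of $\sP_n$ contains good polygons with $d$ arbitrarily large.
\end{proposition}

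\begin{proof}
The map sending a polygon to its angles is open. So the given set contains a polygon with $1,\theta_1,\ldots,\theta_{n-1}$ rationally independent. By Kronecker's theorem, there are integers $b\equiv2\pmod4$ and $m_i$ such that the numbers $\epsilon_i=b\theta_i-m_i$ satisfy
\begin{equation}
\label{eq:b}
|\epsilon_i|<\min(\theta_i,1/n)\quad\text{for all }i.
\end{equation}
This is an open condition, so we can fix dyadic angles which satisfy it, with $d$ large. Since $\sum\epsilon_i$ is an integer, it is zero. The stratum is connected by (B7), because the $a_i$ are distinct.

By the Schwarz--Christoffel formula, $X$ is the curve $w^d=\prod(z-z_i)^{a_i}$ with the form $\omega=w\,dz/\prod(z-z_i)$. Let $\zeta=e^{2\pi i/d}$, and let $H_a\subset H^1(X;\C)$ be the $\zeta^a$-eigenspace of $w\mapsto\zeta w$. For odd $a$ it has dimension $n-2$. The $J$-anti-invariant cohomology is $H^1_-=\bigoplus_{a\text{ odd}}H_a$. As $J$ fixes every cone point, $H^1_-$ is also the anti-invariant relative cohomology, which is the tangent space to the stratum.

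The polygons with our angles are parameterized by side lengths, which range over an open subset of a real vector space of dimension $n-2$. The class $[\omega]\in H_1$ depends linearly on these lengths. Its periods include the side vectors, so these classes span $H_1$ over $\C$. By the countability in (B1), for almost every choice of lengths the tangent space $V$ to the orbit closure of $X$ contains $H_1$. We will show that $V=H^1_-$.

The Galois conjugates of $V$ lie in $H^1_-$, and each $H_a$ with $a$ odd lies in one of them. By (B2) their sum is direct. So there is a subgroup $\mathsf H\subset(\Z/d\Z)^\times$ such that the conjugates are the sums of the $H_a$ over the cosets of $\mathsf H$. We have $-1\in\mathsf H$ because $V$ is real. Hence distinct conjugates are orthogonal for the intersection form.

Suppose $\mathsf H$ is a proper subgroup. The group $(\Z/d\Z)^\times/\{\pm1\}$ is a cyclic $2$-group, so every element of $\mathsf H$ is $\pm1$ modulo $8$. The numbers $1+b$ and $1-b$ are $3$ and $7$ modulo $8$ in some order. So they lie in different cosets. Set
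$$f=w^b\prod(z-z_i)^{-m_i}=\prod(z-z_i)^{\epsilon_i}.$$
By \eqref{eq:b}, the forms $\alpha=f\omega\in H_{1+b}$ and $\alpha'=f^{-1}\omega\in H_{1-b}$ are holomorphic.

By (B2), we can extend $\alpha$ to a smooth family of holomorphic forms $\alpha_t$ on $g_tX$ inside the same flat conjugate. Then $\int\alpha_t\wedge\alpha'=0$ for all $t$. By the Ahlfors--Rauch formula (see \cite{MW18}), the derivative of this integral at $t=0$ is a nonzero multiple of $\int\alpha\alpha'\,\bar\omega/\omega=\int\omega\bar\omega\neq0$. This is a contradiction.
\end{proof}

\section{Handles}
\label{sect:handles}

\begin{lemma}[Raising the orders]
\label{lem:raise}
Suppose the cone points $z,q_1,\ldots,q_{m-1}$ of $W$ have odd order, and $\sigma_i$ are saddle connections from $z$ to $q_i$ with disjoint interiors. Let $k_1,\ldots,k_m$ be sufficiently large odd integers whose sum is divisible by four. Then a surface with these orders can be obtained by successively attaching rectangular tori, each slit parallel to a side and of arbitrary height. At least one torus is attached along each $\sigma_i$. The rest are attached along copies of the $\sigma_i$, or along non-separating closed saddle connections inside earlier tori.
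\end{lemma}

\begin{proof}
Attach one or two tori along $\sigma_i$, so that the order at $q_i$ is correct modulo four. Then the order at $z$ is also correct modulo four. In a torus attached along $\sigma_i$, the closed geodesics perpendicular to the slit through its ends give non-separating loops at $q_i$ and at $z$. Each torus attached along such a loop raises the order there by four.
\end{proof}

From here until section \ref{sect:fold}, $\sQ$ is the stratum in Theorem \ref{thm:limit}. We also write $\beta$ for the homology class of the core of a cylinder $\beta$.

\begin{lemma}[Handles detect cohomology]
\label{lem:detect}
For almost every $Y\in\sQ$ and any two nonzero classes $\kappa,\kappa'\in H^1(Y\sm\Sigma;\R)$, there is a handle cylinder $\beta$ with $\kappa(\beta)\kappa'(\beta)\neq0$.
\end{lemma}

\begin{proof}
We first build $Y_*\in\sQ$ with closed geodesics $c_1,\ldots,c_r$ which span $H_1(Y_*\sm\Sigma;\R)$ and whose intersection graph is connected. In this graph, two curves are adjacent if their algebraic intersection number is nonzero.

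Take a horizontal cylinder. Fold its bottom in half, which creates poles $q_1$ and $q_2$. Divide its top into $m-3$ intervals and fold each one. This creates poles $q_3,\ldots,q_{m-1}$ and one more cone point $z$. A saddle connection between two poles is surrounded by closed geodesics. Choose such a geodesic for the pair $(q_2,q_3)$ and for each pair $(q_1,q_i)$. These span the homology of the punctured sphere.

Now apply Lemma \ref{lem:raise}, using very thin tori. When a thin torus is attached along $\sigma$, each closed geodesic $c$ on our list survives, and the intersection numbers between them do not change. Add to the list the closed geodesics $c'$ and $c''$ of the torus which are parallel and perpendicular to the slit. The list still spans, and
$$c'\cdot c''=\pm1,\qquad c\cdot c'=\pm\,c\cdot\sigma.$$
Since $\sigma$ is nonzero in relative homology, some $c\cdot\sigma$ is nonzero. Also, the curve around $q_i$ and $q_j$ has nonzero intersection number with both $\sigma_i$ and $\sigma_j$. So the final graph is connected.

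For $Y\in\sQ$, let $I(Y)$ be the space of quadratic forms on $H_1(Y\sm\Sigma;\R)$ which vanish on all handle cylinders. Handles persist, so $I(Y')\subset I(Y)$ for $Y'$ near $Y$. Thus the set $U$ where $\dim I$ is smallest is open and $\SL$-invariant, and $I$ is locally constant on it. By (B1), the complement of $U$ is a finite union of submanifolds of real codimension at least two. So $U$ has full measure, and every loop in $\sQ$ based in $U$ can be homotoped into $U$. Hence $I(Y)$ is invariant under monodromy for $Y\in U$.

Transport the $c_i$ to $Y\in U$ along a path. The monodromy group contains the Dehn twists in these curves. So $I(Y)$ is invariant under the group $\mathsf G$ generated by the maps $x\mapsto x+t(x\cdot c_i)c_i$ with $t\in\R$. Let $x$ be the class of a handle cylinder of $Y$. One exists because $\dim I(Y)$ is smallest. It meets some $c_i$, so by connectedness the span of $\mathsf Gx$ contains every $c_i$. Therefore neither $\kappa$ nor $\kappa'$ vanishes identically on $\mathsf Gx$. Any two points of $\mathsf Gx$ lie in the image of a polynomial map $\R^k\to\mathsf Gx$, so the product $\kappa\kappa'$ does not vanish identically either. Thus $\kappa\kappa'\notin I(Y)$.
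\end{proof}

\begin{lemma}[Generic handles]
\label{lem:generic}
For almost every $Y\in\sQ$, every oriented handle cylinder $\beta$ satisfies the following statements.
\begin{enumerate}
\item It is not vertical.
\item The flow on $\widehat Y$ parallel to $\beta$ is ergodic on the complement of the lifts of $\beta$.
\item There are $k_j\to\infty$ such that $\exp(k_jN_\beta)(Y,\beta)\to(Y,\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) is clear. For (2), write $Y$ as a torus $T$ attached to $W$. The periods of $W$ and the lattice of $T$ together form local coordinates. Fix $W$. Its double cover is connected, because it has cone points of odd order. By (B5), for almost every lattice, all closed directions of $T$ are transverse to the slit and ergodic on $\widehat W$. A leaf parallel to $\beta$ which enters the handle leaves it through the same point of the slit. So the flow outside $\beta$ is the flow on $\widehat W$ with a delay at the slit, and it is ergodic. Now apply Fubini's theorem in countably many charts.

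For (3), lift $\nu$ to the space of pairs consisting of a surface and an oriented maximal cylinder. The flow $(Y,\beta)\mapsto\exp(kN_\beta)(Y,\beta)$ preserves the circumference of $\beta$. It also preserves the measure. Indeed, on each $\SL$-orbit it is right translation by a unipotent subgroup, at a speed which is constant along trajectories. By (B6), the pairs with bounded circumference have finite measure. So Poincar\'e recurrence applies.
\end{proof}

\section{Infinitesimal deformations}
\label{sect:deform}

Let $Y\in\sQ$. Each deck transformation $\gamma$ of $\til Y$ satisfies $\dev\circ\gamma=\varepsilon(\gamma)\dev+\text{constant}$, where $\varepsilon(\gamma)=\pm1$. An \emph{infinitesimal deformation} is a function $V:\til\Sigma\to\R^2$ such that for each $\gamma$ there is a matrix $\lambda(\gamma)$ with
$$\varepsilon(\gamma)V\circ\gamma-V=\lambda(\gamma)\,\dev+\text{constant}.$$
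Let $E(Y)$ be the space of such functions, modulo affine functions of $\dev$.

Extend $V$ affinely over the triangles of a triangulation by saddle connections. Then $DV\circ\gamma=DV+\lambda(\gamma)$. So $\lambda$ is a cohomology class on $Y\sm\Sigma$ with values in matrices, depending only on the element of $E(Y)$. The jumps of $DV$ across the edges of $Y$ give linear coordinates on $E(Y)$. Thus $E$ is a vector bundle over $\sQ$, in the orbifold sense, and we fix a continuous norm on it. The group $\SL$ acts on $E$ by $V\mapsto gV$, and this action conjugates $\lambda$ by $g$.

The function $V_\beta$ defines a vector $\xi_\beta\in E(Y)$, which varies continuously with $(Y,\beta)$. We have $\lambda(\xi_\beta)=\beta^*\otimes N_\beta$, where $\beta^*$ is the class given by intersection with $\beta$.

We need two bounds on growth. First, if $\sK\subset\sQ$ is compact, then
\begin{equation}
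\label{eq:cubic}
\|g\xi\|\leq C_\sK\|g\|^3\|\xi\|\qquad\text{when $\xi\in E(Y)$ and $Y,gY\in\sK$.}
\end{equation}
Indeed, two adjacent triangles of $gY$ have diameter $O(\|g\|)$ in $Y$. After subtracting an affine function, $DV=O(\|g\|\|\xi\|)$ on them, and so $V=O(\|g\|^2\|\xi\|)$.

Second, let $E_0=\ker\lambda$. If $\lambda=0$, the differences of $V$ along edges form an anti-invariant cocycle on $\widehat Y$. So $E_0$ is the tensor product of $\R^2$ with the quotient of $H^1_-(\widehat Y;\R)$ by the plane spanned by $dx$ and $dy$. By (B4),
\begin{equation}
\label{eq:gap}
\text{the top Lyapunov exponent of $g_t$ on $E_0$ is less than $2$.}
\end{equation}

We return to the good polygon $P$. By (B3), we may rotate $Q$ so that $g_tQ$ equidistributes. Choose a smooth family $P_s$ of polygons of constant area with $P_0=P$. Let its first two angles be $\pi\theta_1+s/2$ and $\pi\theta_2-s/2$, and keep the others fixed. Let $\dev_s$ be a smooth family of developing maps for $Q(P_s)$. Its derivative at $s=0$ defines $\xi_0\in E(Q)$.

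The linear holonomy of $Q(P_s)$ is $\pm e^{is\kappa_0}$, where $\kappa_0\in H^1(Q\sm\Sigma;\Z)$ is nonzero on a small loop around some cone point. So
$$\lambda(\xi_0)=\kappa_0\otimes\bi,\qquad\text{where }\bi=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Let $\Lambda$ be the closure in $E$ of $\{s\,h\xi_0: s\in\R,\ h\in\SL\}$. The goal of this section is the following.

\begin{proposition}
\label{prop:Lambda}
For every $Y\in\sQ$ and every handle cylinder $\beta\subset Y$, we have $\xi_\beta\in\Lambda$.
\end{proposition}

\begin{lemma}[The holonomy survives]
\label{lem:survive}
For almost every $Y$, there is a $\xi\in\Lambda\cap E(Y)$ with $\lambda(\xi)=\kappa\otimes N$, where $\kappa\neq0$ and $N=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$.
\end{lemma}

\begin{proof}
Let $\Omega\subset\Lambda$ be the set of accumulation points of $g_t\xi_0/\|g_t\xi_0\|$ as $t\to\infty$. Since $e^{-2t}g_t\bi g_{-t}\to N$, each $\xi\in\Omega$ has $\lambda(\xi)=\kappa\otimes N$, with $\kappa$ possibly zero. The set of $Y$ over which $\Omega$ is not contained in $E_0$ is $\sigma$-compact and $g_t$-invariant. By ergodicity, it suffices to show that this set is not null. Suppose it is null.

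By \eqref{eq:gap}, we can choose $\eta\in(0,1)$ so that the top exponent on $E_0$ is below $2-\eta$. Let $\delta=\eta/40$, and choose a compact set $\sK$ whose interior has measure above $1-\delta$. Let $\sG$ be the set of $Y$ such that $Y$ and $g_TY$ lie in the interior of $\sK$, and
$$\|g_T\xi\|<e^{(2-\eta)T}\quad\text{for all $\xi\in\Omega\cap E(Y)$.}$$
This set is open. By Oseledets' theorem and our assumption, $\nu(\sG)>1-3\delta$ for large $T$. Fix such a $T$ with $\log C_\sK<\eta T/4$. Then choose a compact set $\sG'\subset\sG$ whose interior has measure above $1-3\delta$. By the definition of $\Omega$,
$$\|g_{t+T}\xi_0\|\leq e^{(2-\eta)T}\|g_t\xi_0\|\quad\text{for all large $t$ with $g_tQ\in\sG'$.}$$

Select non-overlapping intervals of length $T$, each starting at the first available large time at which $g_tQ\in\sG'$. Let $t$ be the end of one of these intervals. By equidistribution, the earlier gaps have total length at most $3\delta t$ when $t$ is large. There are at most $t/T$ gaps, and the orbit lies in $\sK$ at both ends of each. Applying \eqref{eq:cubic} to the gaps gives
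$$\log\|g_t\xi_0\|\leq(2-\eta)t+9\delta t+\tfrac tT\log C_\sK+O(1)\leq(2-\tfrac\eta2)t+O(1).$$

On the other hand, $\kappa_0$ is a nonzero integral class. So its norm on $g_tQ$ is bounded below whenever $g_tQ\in\sK$. At those times, $\|g_t\xi_0\|\geq c\|\kappa_0\otimes g_t\bi g_{-t}\|\geq c'e^{2t}$. This is a contradiction.
\end{proof}

The next lemma shows that twisting along a cylinder erases everything about a deformation except its holonomy around that cylinder.

\begin{lemma}[Twisting]
\label{lem:twist}
Let $(Y,\beta)$ satisfy statements (2) and (3) of Lemma \ref{lem:generic}. Suppose $\xi\in\Lambda\cap E(Y)$ has $\lambda(\xi)=\kappa\otimes N$, with $N$ nilpotent. If $\kappa(\beta)\neq0$ and $N$ does not annihilate the direction of $\beta$, then $\xi_\beta\in\Lambda$.
\end{lemma}

\begin{proof}
Rotate so that $\beta$ points to the right. Then the lower left entry $N_{21}$ is nonzero. Let $\ell$ and $h$ be the circumference and height of $\beta$. Put $u_k=\left(\begin{smallmatrix}1&k\\0&1\end{smallmatrix}\right)$, and let $k\to\infty$ along the sequence in statement (3). We will show that
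\begin{equation}
\label{eq:twist}
k^{-3}u_k\xi\to N_{21}\,\frac{h\,\kappa(\beta)}{\ell}\,\xi_\beta.
\end{equation}

Represent $\xi$ by a function $V$ which is affine on the triangles of a fixed triangulation of $Y$. Then $DV=FN+O(1)$, where $F$ is constant on triangles and $F\circ\gamma=F+\kappa(\gamma)$. We view $F$ as a function on the universal cover of $u_kY$. We identify $u_kY$ with $Y$ by piecewise affine maps whose derivatives tend to the identity. Subtracting an affine function from $V$, we may assume that $F$ vanishes at a fixed base point.

A segment of length $r$ in $u_kY$ crosses $O(1+kr)$ triangles of the fixed triangulation of $Y$. So, along any subsequence, a further subsequence of $F/k$ converges to a Lipschitz function $F_\infty$, uniformly on each triangle. Horizontal lengths are unchanged by $u_k$, so $\partial_xF_\infty=0$.

To find $\partial_yF_\infty$, let $\phi^k_t$ be the flow on $\widehat Y$ with velocity $(1,-1/k)$, and let $\phi^\infty_t$ be the horizontal flow. Let $\Delta_k(p,t)$ be the increase of $F$ along a lift of the trajectory from $p$ to $\phi^k_t(p)$. Consider the Birkhoff average $\bar\kappa(p)=\lim_t\Delta_\infty(p,t)/t$. It equals $\pm\kappa(\beta)/\ell$ on the two lifts of $\beta$. On their complement it is constant by statement (2). It is also odd under $J$, which reverses the flow. So it is zero there.

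Now set
$$c_k(p,t)=\Delta_k(p,t)-\int_0^t\bar\kappa(\phi^k_s p)\,ds.$$
This is an additive cocycle over an area preserving flow, and it is $O(1+t)$. For fixed $T$, we have $c_k(\cdot,T)\to c_\infty(\cdot,T)$ almost everywhere. Dividing $[0,kt]$ into intervals of length $T$, we obtain
$$\limsup_{k\to\infty}\frac{\|c_k(\cdot,kt)\|_{L^1}}{k}\leq t\,\frac{\|c_\infty(\cdot,T)\|_{L^1}}{T}.$$
The right side tends to zero as $T\to\infty$ by the ergodic theorem. In $u_kY$, a trajectory of $\phi^k$ of duration $kt$ is a downward vertical segment of length $t$. It follows that $\partial_yF_\infty=-\bar\kappa$.

Since $u_kNu_k^{-1}=-k^2N_{21}N_\beta+O(k)$, the derivative of $k^{-3}u_kV$ on $u_kY$ is
$$k^{-3}u_k(DV)u_k^{-1}=-N_{21}(F/k)N_\beta+O(1/k)\ \longrightarrow\ -N_{21}F_\infty N_\beta.$$
The function $-F_\infty$ is locally constant outside $\beta$, and increases linearly by $h\kappa(\beta)/\ell$ across it. Replacing this linear increase by a jump at the central geodesic does not change the integral of $-F_\infty\,dy$ between vertices. Integrating along edges therefore gives \eqref{eq:twist}.
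\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Lambda}]
Let $Y$ satisfy Lemmas \ref{lem:detect}, \ref{lem:generic} and \ref{lem:survive}, and let $\kappa$ be given by the last of these. The class $\beta^*$ is nonzero, since $\beta$ is a primitive curve in a torus summand. By Lemma \ref{lem:detect}, there is a handle cylinder $\beta'$ with $\kappa(\beta')\neq0$ and $\beta\cdot\beta'\neq0$. It is not vertical, so Lemma \ref{lem:twist} gives $\xi_{\beta'}\in\Lambda$. The cylinders $\beta$ and $\beta'$ cross, so they are not parallel. A second application gives $\xi_\beta\in\Lambda$. This proves the statement for almost every $Y$. It follows for all $Y$ because handle cylinders persist and $\Lambda$ is closed.
\end{proof}

\section{Finite deformations}
\label{sect:finite}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
By Proposition \ref{prop:Lambda}, there are $s_j\in\R$ and $h_j\in\SL$ with $h_jQ\to Y$ and $s_jh_j\xi_0\to\tau\xi_\beta$. Set $L_j=\|h_j\|$. Applying $\lambda$, we get
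$$s_j\,\kappa_0\otimes h_j\bi h_j^{-1}\to\tau\beta^*\otimes N_\beta.$$
Evaluate this on a small loop around a cone point where $\kappa_0$ is a nonzero integer. The class $\beta^*$ vanishes on all such loops, and $\|h_j\bi h_j^{-1}\|=L_j^2$. Therefore
\begin{equation}
\label{eq:small}
s_jL_j^2\to0.
\end{equation}
We will take $P_j=P_{s_j}$.

Fix a triangulation $\sT$ of $Y$ which contains $\partial\beta$. For large $j$ it is also a straight triangulation of $h_jQ$, and so of $Q$. Fix three points of $\til\Sigma$. Let $A_j(s)$ be the signed area of their images under $\dev_s$, using this identification of $Y$ with $Q$. Let $A(t)$ be the signed area of their images under $\dev+tV_\beta$. Since $V_\beta$ takes values in a line, $A(t)$ is affine in $t$. It is constant if the points are the corners of a triangle of $\sT$.

Triangulate $P$ by diagonals, and lift this to a triangulation $\sT_0$ of all the surfaces $Q(P_s)$. Our three points are joined by a chain of $O(L_j)$ triangles of $\sT_0$. Normalize the developing maps on one triangle of this chain. Each edge in the chain then develops to a vector $\rho(s)e^{i\vartheta(s)}$. Here $\rho$ is a length in $P_s$, and $\vartheta$ is a signed sum of $O(L_j)$ angles in $P_s$. So the differences of the three developed points are $O(L_j)$, with first derivatives $O(L_j^2)$ and second derivatives $O(L_j^3)$. Hence $A_j''=O(L_j^4)$. By \eqref{eq:small},
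\begin{equation}
\label{eq:taylor}
A_j(ts_j)=A_j(0)+ts_jA_j'(0)+o(1)\quad\text{uniformly for }t\in[0,1].
\end{equation}

Convergence in $E$ means that
$$s_jh_j\,\tfrac{d}{ds}\dev_s\big|_{s=0}=V_j+\mathsf a_j\circ h_j\dev_0,$$
where $\mathsf a_j$ is an affine map and $V_j\to\tau V_\beta$ at each vertex. As $h_j$ preserves area,
$$s_jA_j'(0)=\operatorname{tr}(D\mathsf a_j)\,A_j(0)+\tau A'(0)+o(1).$$
Sum this over the triangles of $\sT$. The left side sums to zero, because $P_s$ has constant area, and each $A'(0)$ is zero. So $\operatorname{tr}(D\mathsf a_j)\to0$. With \eqref{eq:taylor}, this shows that for every triple of vertices
\begin{equation}
\label{eq:areas}
A_j(ts_j)\to A(t\tau)\quad\text{uniformly for }t\in[0,1].
\end{equation}

In particular, for large $j$ all triangles of $\sT$ have positive signed area for all $s$ between $0$ and $s_j$. We claim that $\sT$ is a straight triangulation of $Q(P_s)$ for all these $s$. This holds at $s=0$, and it is an open condition. It is also closed. Indeed, the surface glued from the developed triangles varies continuously while their areas stay positive, and its isometries to $Q(P_s)$ pass to a limit.

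Signed areas determine a configuration of points up to an area preserving affine map. So \eqref{eq:areas} with $t=1$ shows that $Q(P_j)\to Y^\tau$.

Finally, the edges of $\sT$ have length $O(L_j)$ in $Q(P_j)$. A path crossing boundedly many triangles of $\sT$ can therefore be homotoped to cross $O(L_j)$ triangles of $\sT_0$. Its parallel transport differs from that in $Q$ by $O(s_jL_j)$, which tends to zero.
\end{proof}

\section{Folding a ribbon}
\label{sect:fold}

We now prove Theorem \ref{thm:fold}. We first fold $K$ onto a surface glued from rectangles by horizontal shears, in a way that kills its homology. Then we place that surface inside some $Y^\tau$.

The \emph{velocity} of a non-horizontal line is $dx/dy$. It is unchanged by a half-turn, and a horizontal shear adds a constant to it. A \emph{door} is a pair of intervals of the same length on horizontal sides of rectangles, glued by a translation or a half-turn. A door may be \emph{sheared}. This means that the affine structure across it is chosen so that velocities change by a given constant in one direction, and by its negative in the other. The ends of doors are vertices.

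\subsection*{Switches and bands}
The horizontal flow on the surface defining $K$ is minimal. So the maximal horizontal segments through the cusps end on the boundary, and they cut $K$ into rectangles. Thicken each segment, on the side opposite its slit, to a rectangle of small height $\eta$. Also mark off a rectangle of height $\eta$ across the middle of each remaining rectangle. We call all these thin rectangles \emph{switches}.

The rest of $K$ consists of rectangles which we call \emph{bands}. They are attached to the switches along their horizontal sides. We take $\eta$ smaller than all their heights. Each band has one end on a switch with no cusp. At its other end, at most one corner is a cusp.

Take a long rectangle $R$ of height $\eta$. Place all the switches in $R$ by translations, far apart from each other.

\subsection*{The route of a band}
Consider a band of width $\ell$ and height $h$. It leaves the top of $R$ along an interval $T$, and returns to the bottom of $R$ along an interval $B$. Turning the picture by $\pi$ if necessary, we may assume that $B$ lies on a switch with no cusp.

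Extend $T$ and $B$ by length $2$ at each end which is not a cusp, to get intervals $\widehat T$ and $\widehat B$. Let $T'$ be the translate of $T$ by $\delta=\pm1$, with the sign chosen so that $T'$ lies in the interior of $\widehat T$. Let $\mu$ be the velocity of the parallelogram in $R$ which joins $B$ to $T'$. By spacing the switches suitably, we can make the numbers $\mu$ distinct for distinct bands, and as large in absolute value as we like. Set
$$H=\frac{h-\eta}4,\qquad f=-\frac{\mu H}2.$$

Take a new wide rectangle $G=[-M,M]\times[0,H]$, and make three doors.
\begin{enumerate}
\item Glue $\widehat T$ to the bottom of $G$ by a translation, with no shear. The midpoint of $T$ goes to $x=f-\delta/2$.
\item Let $F$ be the interval of length $\ell+4$ centered at $x=f$ on the top of $G$. Glue it to $-F$ by $x\mapsto-x$. Shear this door so that velocities increase by $\mu$ on passing from $F$ to $-F$.
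\item Glue $\widehat B$ to the bottom of $G$ by a half-turn. The midpoint of $B$ goes to $x=5f$. Shear this door so that velocities increase by $2\mu$ on passing from $R$ to $G$.
\end{enumerate}
The four intervals on $G$ are disjoint, since $|f|$ is large.

Follow the vertical strip of width $\ell$ which leaves $R$ through $T$. Its center line takes the following route.
\begin{center}
\begin{tabular}{cccll}
Rectangle & Direction & Velocity & From & To\\ \hline
$G$ & up & $0$ & $x=f-\delta/2$ & $x=f-\delta/2$\\
$G$ & down & $\mu$ & $x=-f+\delta/2$ & $x=f+\delta/2$\\
$R$ & down & $\mu$ & midpoint of $T'$ & midpoint of $B$\\
$G$ & up & $3\mu$ & $x=5f$ & $x=-f$\\
$G$ & down & $2\mu$ & $x=f$ & $x=5f$
\end{tabular}
\end{center}
The strip then re-enters $R$ through $B$, moving up with velocity zero. Its total height is $4H+\eta=h$. So it is an affinely immersed image of the band, correctly attached at both ends. It meets no vertex, except possibly a cusp at a corner of $T$.

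Do this for every band, with a separate rectangle $G$ for each. Let $B_K$ be the resulting surface with boundary. We have constructed an affine immersion $K\to B_K$, which sends cusps to vertices and avoids vertices elsewhere. It has two further properties.
\begin{itemize}
\item \emph{It is zero on homology.} With its vertices removed, $B_K$ retracts onto the graph dual to the doors. Each band crosses each of its three doors once in each direction.
\item \emph{It is separated.} The four passages through each $G$ have distinct velocities. In $R$, the switches are disjoint and have velocity zero, while the other passages have distinct nonzero velocities.
\end{itemize}

\subsection*{Replacing the shears by a handle}
Approximate the shear of each sheared door $e$ by $n_e\tau$, where $n_e$ is a nonzero integer and $\tau$ is small. Take three horizontal cylinders $\beta^-,\beta,\beta^+$ with the same large circumference and the same tiny height. Let $\sigma$ be a long proper arc of the circle. Over $\sigma$, glue the top of $\beta^-$ to the bottom of $\beta$, and the top of $\beta$ to the bottom of $\beta^+$. Over the complementary arc, glue the top of $\beta$ to its own bottom. Then the closure of $\beta$ is a slit torus bounded by two copies of $\sigma$.

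A \emph{window} is the vertical rectangle through all three cylinders over a closed subinterval of the interior of $\sigma$. For each sheared door $e$, choose $|n_e|$ windows as wide as $e$, with all windows disjoint. Unglue $e$ and insert its windows in series, with no shears. Insert them upside down if necessary, so that refraction by $\tau$ along $\beta$ reproduces the shear $n_e\tau$.

After refraction, the development along each route is as close as we like to what it was in $B_K$. To arrange this, we first choose $\tau$ and the $n_e$, and then make the cylinders thin. The routes cross the sheared doors away from their ends, and the cusps lie only on unsheared doors. Each route crosses each window once in each direction. So the proof of Lemma \ref{lem:stable} applies. It gives an immersed $\epsilon$-deformation of $K$ which is still zero on homology and separated on $C$.

\subsection*{Closing up}
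Glue together the vertical sides of $R$, and those of each $G$. We now have a connected surface made of horizontal cylinders, glued by translations and half-turns along some boundary intervals. Every vertex lies on the boundary. The immersed surface does not meet the interior of any unglued interval.

Gluing a short unglued interval in one boundary component to one in another merges the two components. So we may assume that the boundary is connected. Fold $m-1$ short unglued intervals in half, which creates $m-1$ poles. Divide every remaining unglued interval into four equal parts. Glue the first part to the third, and the second to the fourth, by half-turns. This identifies all five division points.

We obtain a closed half-translation surface whose cone points are the $m-1$ poles and one further point $z$. The order of $z$ is odd, since $m$ is even. The cylinder $\beta$ is a handle cylinder. The folded intervals are saddle connections from $z$ to the poles, and their interiors miss both the handle and the immersed surface.

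This surface depends only on $K$, $C$, $\epsilon$ and $m$. Apply Lemma \ref{lem:raise} to reach the orders of $\sQ$, choosing the heights of the tori to give the required area. These attachments do not disturb the handle or the immersed surface. The result is the desired $Y$, and Theorem \ref{thm:fold} is proved. \qed

\section{Proofs of the main results}
\label{sect:proofs}

\begin{proposition}
\label{prop:open}
Fix a ribbon $K$, a compact subset $C$ of its interior, and $\epsilon>0$. There is an open and dense set of $P\in\sP_n$ for which $M_P$ contains a copy of an $\epsilon$-deformation of $K$ which is separated on $C$.
\end{proposition}

\begin{proof}
Let $\mathcal U\subset\sP_n$ be a small open ball. By Proposition \ref{prop:good}, it contains a good polygon $P$ with $d$ very large. The orders of $Q$ are then large, and so is its area, which is $d$ times the area of $P$. Apply Theorem \ref{thm:fold}, with a smaller $\epsilon$, and then Theorem \ref{thm:limit} and Lemma \ref{lem:stable}. We obtain $P_j\in\mathcal U$ and copies $\iota_j$ of deformations of $K$ in $Q(P_j)$, separated on $C$. These project to copies in $M_{P_j}$.

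We check that the projections are separated on $C$ for large $j$. If not, a nontrivial deck transformation of $Q(P_j)\to M_{P_j}$ carries $D_x\iota_j$ to $D_{x'}\iota_j$ for some $x,x'\in C$. Such a transformation rotates lines in $Q$ by an angle at least $2\pi/d$ away from $\pi\Z$. But $D\iota_j$ is parallel in $Q(P_j)$. By the last statement of Theorem \ref{thm:limit}, the images of a fixed vector under $D_x\iota_j$ and $D_{x'}\iota_j$ span lines whose directions in $Q$ differ by $o(1)$. This is a contradiction.

Fix a large $j$. By Lemma \ref{lem:stable}, the conclusion holds on a neighborhood of $P_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
Enlarge $C$ to a compact neighborhood of itself. Choose a compact connected polygonal subsurface which contains $C$ in its interior. Its boundary is nonempty. Glue it to a copy of itself rotated by $\pi$, identifying corresponding boundary edges by translation, as in the construction of $S_1$. This gives a closed translation surface, on which we mark the boundary vertices. After a rotation, it has no horizontal saddle connection. Cutting short slits gives a ribbon $K$ with $C$ in its interior.

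Let $P$ be as in Proposition \ref{prop:open}. The copy $\iota:K'\to M_P$ is zero on homology, so away from the cusps it lifts to $S_P$. The derivative of the lift is a constant matrix $A^{-1}\in\SL$. Two points with the same image in $S_P$ have the same image and derivative in $M_P$. So the lift is injective on $C$. Composing with $K\to K'$ gives an $\epsilon$-embedding in $A(S_P)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dense}]
Consider the compact translation surfaces with nonempty boundary and no interior cone points which are glued from finitely many triangles with rational edge vectors. There are countably many. Exhaust the interior of each by a sequence of compact sets, and apply Theorem \ref{thm:universal} to each of these sets with each $\epsilon=1/k$. The intersection of the resulting open dense sets is residual.

Any compact subset of a non-compact translation surface has a triangulated neighborhood. The edge vectors of the triangulation are constrained only by rational linear equations, so they can be approximated by rational ones. Hence for $P$ in our residual set, every such compact set has $\epsilon$-embeddings in the orbit of $S_P$ for all $\epsilon$. Now use an exhaustion of the given surface.
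\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:periodic}]
Let $K$ be the ribbon obtained from a torus with one marked point. It is a torus cut along one vertical segment. A small deformation $K'$ is a translation surface of genus one bounded by two segments. These have equal holonomy, because the boundary is null-homologous. So $K'$ is a flat torus $\R^2/\Gamma$ cut along a segment, whose ends are the cusps. Let $v$ be the holonomy of the segment and $a$ the area of the torus.

Each primitive $w\in\Gamma$ with $0<|w\wedge v|<a$ determines a cylinder in $K'$. It has a cusp on each boundary component, and its width is less than $a/|w|$. There are infinitely many such $w$. If $v$ is not parallel to a vector of $\Gamma$, this follows from Dirichlet's theorem. If $v$ is parallel to a primitive vector $w_0$, then $|v|<|w_0|$, and every $w\in\Gamma$ with $w\wedge w_0=a$ works.

For $P$ in the open dense set of Proposition \ref{prop:open}, these cylinders map to cylinders in $M_P$. The images are maximal, since cusps map to vertices. Their widths tend to zero. So they give infinitely many distinct families of periodic billiard paths in $P$.
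\end{proof}

\end{document}
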